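\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\sT}{\mathsf T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bd}{\mathbf d}
\newcommand{\bD}{\mathbf D}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
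\newcommand{\tp}{\tilde p}
\newcommand{\tq}{\tilde q}
\newcommand{\tc}{\tilde c}
\newcommand{\by}{\bar y}
\newcommand{\Lb}{\underline L}

\begin{document}

\title{Universal rates of singularity formation for Poiseuille flow of the full Ericksen--Leslie system in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove stable finite time blowup for the Poiseuille system of the full Ericksen--Leslie model in dimension two, for every degree $k\ge1$ and all dissipative Leslie coefficients. The blowup rate is found exactly, and its constant does not depend on the viscosities. For $k\ge2$, every singularity below three times the ground state energy has this rate. For $k=1$, the only other possibility is a collapse faster than $(T-t)^{3/2}$.
\end{abstract}

\section{Introduction}

In a nematic liquid crystal the molecules move as in a fluid while their long axes stay roughly parallel. The theory of Ericksen \cite{Er} and Leslie \cite{Le} describes such a material by a velocity $\bu$ and a unit director $\bd$. When the elastic constants are equal and the inertia of the director is kept, the equations are
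\begin{equation}\label{EL}
\begin{cases}
\dot\bu+\nabla\Pi=\nabla\cdot\sigma-\nabla\cdot(\nabla\bd\odot\nabla\bd),\qquad \nabla\cdot\bu=0,\\
\ddot\bd+\gamma_1\bN+\gamma_2\bD\bd=\Delta\bd+\gamma_0\bd,\qquad |\bd|=1.
\end{cases}
\end{equation}
Here the dot is the material derivative, $\Pi$ and $\gamma_0$ are Lagrange multipliers, $\bD$ and $\boldsymbol\omega$ are the symmetric and skew parts of $(\partial_j\bu^i)$, $\bN=\dot\bd-\boldsymbol\omega\bd$, and
\[
\sigma=\mu_1(\bd^T\bD\bd)\bd\otimes\bd+\mu_2\bN\otimes\bd+\mu_3\bd\otimes\bN+\mu_4\bD+\mu_5(\bD\bd)\otimes\bd+\mu_6\bd\otimes(\bD\bd).
\]
The coefficients satisfy $\gamma_1=\mu_3-\mu_2$ and $\gamma_2=\mu_6-\mu_5=\mu_2+\mu_3$. Classical solutions exist locally, and globally for small data under a damping condition \cite{JiL}. In one dimension, unequal elastic constants produce cusps \cite{CHL,CS}.

This paper concerns the geometric singularity on the axis of a Poiseuille flow
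\[
\bu=(0,0,v(r,t)),\qquad \bd=\big(\sin\phi(r,t)\cos k\theta,\ \sin\phi(r,t)\sin k\theta,\ \cos\phi(r,t)\big).
\]
For an integer $k\ge1$ we study the system
\begin{equation}\label{sys}
\begin{cases}
\displaystyle v_t=\frac1r\Big(r\sg(\phi)v_r+r\sh(\phi)\phi_t\Big)_r,\\[2mm]
\displaystyle \phi_{tt}+\gamma_1\phi_t=\frac1r(r\phi_r)_r-k^2\frac{\sin2\phi}{2r^2}-\sh(\phi)v_r,
\end{cases}
\end{equation}
with $\phi(0,t)=0$, $\phi(\infty,t)=\pi$ and $(\phi,\phi_t,v)|_{t=0}=(\phi_0,\phi_1,v_0)$, where
\[
\sg=\mu_1\sin^2\phi\cos^2\phi+\frac{\mu_5-\mu_2}2\sin^2\phi+\frac{\mu_3+\mu_6}2\cos^2\phi+\frac{\mu_4}2,\qquad
\sh=\frac{\gamma_1+\gamma_2\cos2\phi}2.
\]
Our only assumptions on the coefficients are
\begin{equation}\label{diss}
\gamma_1>0,\qquad \sg>0,\qquad \gamma_1\sg\ge\sh^2 .
\end{equation}
Under them the following energy does not increase:
\[
E(t)=\pi\int_0^\infty\Big(\phi_t^2+\phi_r^2+\frac{k^2\sin^2\phi}{r^2}+v^2\Big)r\,dr .
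\]
Its least value is $4k\pi$, attained at the harmonic maps $I(r/\la)$, where $I(y)=2\arctan y^k$.

For $k=1$, \eqref{sys} is an exact reduction of \eqref{EL}; see Appendix~\ref{appA}. For $k\ge2$ the horizontal part of $\bd$ is not parallel to $\nabla v$, and we regard \eqref{sys} as a model problem. It was proposed, with $\sg=\sh=1$ and $\gamma_1=2$, by Chen, Huang and Xu \cite{CHX}. For $k\ge4$ they found data for which $\phi$ concentrates $I(r/\la(t))$ at a finite time $T$, with
\[
(T-t)|\log(T-t)|^{-1/2}\lesssim\la(t)\lesssim T-t .
\]
(Our $\la$ is the reciprocal of theirs.) For $k=1$ and the same coefficients, Chen, Huang, Xu and Zhang \cite{CHXZ} constructed global weak solutions, and showed that a singularity, if there is one, produces a harmonic map along a sequence of times.

We prove the following theorem for strong solutions, that is, for $(\phi,\phi_t,v)$ of class $H^2\times H^1\times H^1$.

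\begin{theorem}\label{main}
Let $k\ge1$ and assume \eqref{diss}.

{\rm(a)} There is an open set of data whose solutions blow up at a finite time $T$ by concentrating one harmonic map at the scale
\begin{equation}\label{rate}
\la(t)=(1+o(1))(T-t)\times
\begin{cases}
\dfrac2e\,e^{-\sqrt{|\log(T-t)|}},&k=1,\\[3mm]
2\left(\dfrac{\pi}{2k^2(k-1)\sin(\pi/k)\,|\log(T-t)|}\right)^{\frac1{2k-2}},&k\ge2.
\end{cases}
\end{equation}
This set contains smooth data with $v_0=0$ and energy arbitrarily close to $4k\pi$.

{\rm(b)} Every solution with $E(0)<12k\pi$ that blows up in finite time concentrates exactly one harmonic map. If $k\ge2$, its scale satisfies \eqref{rate}. If $k=1$, it satisfies either \eqref{rate} or $\la(t)=o((T-t)^{3/2})$.
\end{theorem}

\begin{remark}
Theorem~\ref{detail} gives a fuller statement, which covers one-bubble singularities of any energy. Part (b) determines the rate of the solutions of \cite{CHX}. We do not treat singularities with several bubbles, and we do not decide whether the second alternative for $k=1$ occurs.
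\end{remark}

Without the viscous terms, the equation for $\phi$ is the equivariant wave map equation. For that equation, Struwe \cite{St} proved bubbling at a singularity, and soliton resolution was developed in \cite{CKLS,JK,JL}, among other works. Blowup was constructed by Rodnianski and Sterbenz \cite{RS} for $k\ge4$ and by Krieger, Schlag and Tataru \cite{KST} for $k=1$. Rapha\"el and Rodnianski \cite{RR} obtained, for each $k$, an open set of data with a rate of the form \eqref{rate}, up to a bounded factor when $k=1$. Kim \cite{Kim} identified that factor as $2/e$. Smooth wave maps with $k=1$ can also collapse faster \cite{Je}. These results on rates concern specially prepared data. For arbitrary singularities with $k\ge2$, Jendrej, Yin and Zhao \cite{JYZ} showed that the radiation cannot be smooth.

The main difficulty in part (b) is that only the excess energy is small near the singularity. Nothing is known at first about higher norms or about the sign of $\dot\la$. We use a weighted Morawetz estimate for the Bogomol'nyi quantity $q=\phi_r-k\sin\phi/r$. The multiplier belongs to the family used in \cite{RS}, and $q$ is an instance of the generalized Hasimoto transform \cite{CSU}. With the weight $r$, the estimate holds down to $k=1$, and a null structure allows us to close it with small excess energy alone. The fluid enters only through its shear stress, whose extra regularity was noticed in \cite{CHL,CHX}. For $k\ge2$ the rate is read from the flux through the light cone, a mechanism that goes back to \cite{BOS,RR}. We compute this flux from a closed formula for the profile in terms of Chebyshev polynomials. For $k=1$ we test the equations against a weight that is singular on the cone, in the spirit of \cite{Kim}.

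Section 2 contains the local theory and the energy estimates, and Section 3 the detailed statement. The scale and the profiles are introduced in Section 4. Section 5 derives the qualitative behavior of $\la$ from a weighted estimate, which is proved in Section 6. Section 7 establishes blowup and computes the rates. The appendices contain the derivation of \eqref{sys} and the quantization of the concentrated energy.

\section{Local solutions and energy estimates}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(r\,dr)$. Put $\|\psi\|_H^2=\|\psi_r\|^2+\|\psi/r\|^2$, so that $\|\psi\|_\infty\le\|\psi\|_H$. Let
\[
L=\partial_t+\partial_r,\qquad \Lb=\partial_t-\partial_r,\qquad \Delta_j=\partial_r^2+\frac1r\partial_r-\frac{j^2}{r^2},\qquad \Box=\partial_t^2-\Delta_0 .
\]
From now on a dot means $d/dt$. We fix a smooth nonincreasing cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

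Set $p=\phi_t$ and $\cT(\phi)=\Delta_0\phi-k^2\sin2\phi/(2r^2)$, and introduce
\[
f=\sg v_r+\sh p,\qquad m=\sh/\sg,\qquad a=\gamma_1-\sh^2/\sg\ge0 .
\]
The coefficients are smooth functions of $\cos2\phi$, so $|a'(\phi)|\lesssim|\sin\phi|$. System \eqref{sys} gives
\begin{equation}\label{pf}
p_t=\cT(\phi)+F,\qquad F=-ap-mf,\qquad (f/\sg-mp)_t=\Delta_1f .
\end{equation}

Let $\cH^s$ consist of the functions $\psi(r)$ with $\psi e^{ik\theta}\in H^s(\R^2)$. Fix a smooth $\phi_*$ that vanishes near $0$ and equals $\pi$ for $r\ge1$, and let
\[
X=(\phi_*+\cH^2)\times\cH^1\times H^1_{\rm rad}(\R^2).
\]
A \emph{strong solution} satisfies $(\phi,p,v)\in C([0,T);X)$ and $f\in L^2_{\rm loc}([0,T);\cH^1)$. Thus the condition for the fluid on the axis is $f=0$, and no value of $v$ is prescribed there. This agrees with the system in \cite[Theorem 3.1]{CHX}, where $f$ is called $h_t$.

\begin{lemma}\label{local}
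Each datum in $X$ has a unique maximal strong solution, which depends continuously on the datum, and $E$ is nonincreasing. Put
\[
\Gamma(t)=1+\|F\|+\|mf\|_H .
\]
For every finite $T_1$, on $[0,\min(T,T_1))$ we have
\begin{equation}\label{K}
\sup\big(\|f\|+\|F\|\big)+\int\big(\|f\|_H^2+\Gamma^2\big)dt\le K,
\end{equation}
where $K$ depends on the solution only through upper bounds for $E(0)$, $\|f(0)\|$ and $T_1$. If $T<\infty$, then $(\phi-\phi_*,p)$ is unbounded in $\cH^2\times\cH^1$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_*+U$. For $U\in\cH^2$, both $U_r$ and $U/r$ belong to $L^2\cap L^6$. Hence $U\mapsto\cT(\phi)-\Delta_kU$ is Lipschitz on bounded sets from $\cH^2$ to $\cH^1$.

Let $(U,p)$ lie in a ball of $C([0,t];\cH^2\times\cH^1)$. After substituting for $\phi_t$ and $p_t$, the last equation of \eqref{pf} reads $f_t-\sg\Delta_1f=\alpha_1f+\alpha_2$, with $\alpha_1$ bounded and $\alpha_2\in L^\infty L^2$. Since $\partial_r\sg(\phi)\in L^4$, the operator $-\sg\Delta_1:\cH^1\to(\cH^1)^*$ is bounded and satisfies G\aa rding's inequality. So there is a unique solution $f\in CL^2\cap L^2\cH^1$, and it is Lipschitz in $(U,p)$ and $f(0)$. The norm and the Lipschitz constant of $F$ in $L^1\cH^1$ are then $O(\sqrt t)$, and the wave equation for $U$ is solved by contraction. Finally we set $v=v_0+\int_0^t(f_r+f/r)\,dt'$.

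Integration by parts gives $\dot E=-2\pi\int(ap^2+f^2/\sg)\,r\,dr$. Testing the last equation of \eqref{pf} with $f$, we get
\[
\frac12\frac d{dt}\|\sg^{-1/2}f\|^2+\|f\|_H^2=-\frac12\big\langle(1/\sg)'p,f^2\big\rangle+\langle m'p^2,f\rangle+\langle\cT(\phi)+F,mf\rangle .
\]
With constants depending on $E(0)$, we have $|\langle\cT(\phi),\psi\rangle|\lesssim\|\psi\|_H$ and $\|mf\|_H\lesssim\|f\|_H$. The right side is therefore at most $\frac12\|f\|_H^2+C(1+\|f\|^2)$. Gronwall's inequality proves \eqref{K}, and the continuation criterion follows.
\end{proof}

Next we record the weighted identity. For any functions $\psi$ and $h$, the quantity $z=L\psi+h$ satisfies
\begin{equation}\label{factor}
\Lb\Big(rz+\frac\psi2\Big)=r\Box\psi-\frac z2-\frac h2+r\Lb h .
\end{equation}

\begin{lemma}\label{weighted}
Let $R=T_1-t$. Let $W\ge0$ be $C^1$, with $W$ and $rLW$ bounded. Suppose that on a time slab of the cone $0<r<R$,
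\begin{equation}\label{first}
L\psi=z+G_1,\qquad \Lb\zeta=-\frac z2-\frac Wr\psi+G_2,\qquad \zeta:=rz+\frac\psi2,
\end{equation}
where $\psi/r,z,G_1,G_2\in L^2(r\,dr\,dt)$. Then
\begin{multline*}
\frac d{dt}\int_0^R\big[\zeta^2+(W+\tfrac14)\psi^2\big]dr+\int_0^R\Big[z^2+\frac{W\psi^2}{r^2}\Big]r\,dr+2(W+\tfrac14)\psi^2\Big|_{r=R}\\
=\int_0^R\big[(LW)\psi^2+2(W+\tfrac14)\psi G_1+2\zeta G_2\big]dr .
\end{multline*}
\end{lemma}

\begin{proof}
Expand $\Lb(\zeta^2)+L((W+\frac14)\psi^2)$ by \eqref{first}. The terms in $z\psi$ cancel, leaving $-rz^2-W\psi^2/r$ plus the integrand on the right. Integrate against $1-\chi(r/\delta)$. The cutoff error is at most $C\iint_{r<2\delta}(z^2+\psi^2/r^2)\,r\,dr\,dt$, which tends to zero with $\delta$.
\end{proof}

\section{Setup and detailed results}

Let $J=yI'=k\sin I=2ky^k/(1+y^{2k})$, and set
\[
q=\phi_r-\frac{k\sin\phi}r,\qquad c=k\cos\phi,\qquad A=\partial_r-\frac cr,\qquad W(\phi)=1+k^2+2k\cos\phi .
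\]
The equation for $\phi$ becomes
\begin{equation}\label{dirac}
q_t=Ap,\qquad p_t=q_r+\frac{1+c}rq+F=-A^*q+F .
\end{equation}
Differentiating the first equation in time gives
\begin{equation}\label{qeq}
\Box q+\frac{W(\phi)}{r^2}q=\frac{k\sin\phi}r(p^2-q^2)+AF .
\end{equation}
With $\mathrm e=p^2+\phi_r^2+k^2\sin^2\phi/r^2$ and $R=T_1-t$, we also have
\begin{align}
\int_0^R\mathrm e\,r\,dr&=\int_0^R(p^2+q^2)\,r\,dr+2k\big(1-\cos\phi(R,t)\big),\label{bog}\\
\frac d{dt}\int_0^R(p^2+q^2)\,r\,dr&=-R\,(p-q)^2\big|_{r=R}+2\int_0^RpF\,r\,dr .\label{flux}
\end{align}

\subsection{Statement of the results}

When $T<\infty$ we write $\tau=T-t$. The next proposition is proved in Appendix~\ref{appB}, independently of Sections 4--7.

\begin{proposition}\label{quant}
If $T<\infty$, then $\int_0^\tau\mathrm e\,r\,dr\to4kN$ for an integer $N\ge1$. If $N=1$, there is a sign $\iota$ such that
\[
\int_0^\tau(p^2+q^2)\,r\,dr\to0,\qquad \phi(\theta\tau,t)\to\iota\pi\quad\text{for every }\theta\in(0,1].
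\]
If $E(0)<12k\pi$, then $N=1$ and $\iota=1$.
\end{proposition}

\begin{theorem}\label{detail}
Let $k\ge1$ and assume \eqref{diss}.

{\rm(i)} Suppose that $T<\infty$ and $N=1$. There is a $C^2$ function $\la(t)$, defined near $T$, such that
\begin{equation}\label{conv}
\|\phi-\iota I(\cdot/\la)\|_{H(0,\tau)}+\|\phi_t\|_{L^2(0,\tau)}\to0 .
\end{equation}
Either \eqref{rate} holds, or $k=1$ and $\la=o(\tau^{3/2})$. In the first case the vorticity also blows up: $\int_0^t\|v_r\|_\infty dt'\gtrsim|\log\tau|$ near $T$.

{\rm(ii)} The data for which $T<\infty$, $N=1$ and \eqref{rate} holds form an open subset of $X$. For all small $\la_0>0$ this set contains
\begin{equation}\label{data}
\phi_0=\pi+\chi(r)\big(I(r/\la_0)-\pi\big),\qquad \phi_1=\la_0^{-3/4}\chi(r)J(r/\la_0),\qquad v_0=0 .
\end{equation}
\end{theorem}

For the data \eqref{data}, $\|\phi_1\|^2\lesssim\la_0^{1/2}|\log\la_0|$ and $E(0)\to4k\pi$ as $\la_0\to0$. So Theorem~\ref{main} follows from these two statements. The value of $\phi$ at infinity plays no role in Sections 4--7. By the symmetry $(\phi,v)\mapsto(-\phi,-v)$ we may therefore take $\iota=1$.

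\section{The scale $\la(t)$ and the profiles}

Fix $T_1$ and let $R=T_1-t$. In Sections 4--7, norms are taken over $(0,R)$, except in the definition of $\Gamma$. For a small $\eta>0$, we call the solution \emph{trapped} on a time interval starting at $t_0$ if, on that interval,
\begin{equation}\label{trap}
0<R\le\eta,\qquad \|p\|+\|q\|\le\eta,\qquad \phi(\eta R,t)\ge\pi/2 .
\end{equation}
Unless stated otherwise, constants depend only on $k$ and the Leslie coefficients.

Given $\la$, put $y=r/\la$ and $\by=\max(1,y)$. The functions $I$ and $J$ are evaluated at $y$. Fix $0\le Z\in C_c^\infty(\frac12,2)$ with $\int JZ\,dy=1$, and write $[\psi]=\int\psi(\la y)Z(y)\,dy$.

\begin{lemma}\label{ode}
Let $2\la\le R$ and $\psi_r-\hat c\,\psi/r=h$, where $|\hat c-k\cos I|\le\frac14$. Let $\varpi=r^s\by^{-j}$ with $|s|\le k-\frac12$ and $0\le j\le2$. Then
\[
\|\varpi\psi\|_\infty+\|\varpi\psi/r\|+\|\varpi\psi_r\|\lesssim\|\varpi h\|+\la^s|[\psi]| .
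\]
The same holds with $\psi(\la)$ in place of $[\psi]$.
\end{lemma}

\begin{proof}
Let $Y=\exp\int_\la^r\hat c\,dr'/r'$. Then $\psi=\psi(\la)Y+Y\int_\la^rh/Y\,dr'$. For $r'$ between $\la$ and $r$,
\[
\frac{(\varpi Y)(r)}{(\varpi Y)(r')}\lesssim\min\Big(\frac r{r'},\frac{r'}r\Big)^{1/4}.
\]
Young's inequality in the variable $\log r$ gives the version with $\psi(\la)$. Since $[Y]\approx1$, applying $[\cdot]$ to the formula for $\psi$ gives the other version.
\end{proof}

\begin{lemma}\label{scale}
For a trapped solution there is a unique $\la(t)\in(0,R/2)$ with $[\phi-I]=0$. It is $C^2$ in $t$. With $b=-\dot\la$ and $\gamma=b/\la$,
\[
\|\phi-I\|_H+\la/R+|b|\lesssim\eta .
\]
\end{lemma}

\begin{proof}
Choose $r_0\le\eta R$ with $\phi(r_0)=\pi/2$. The function $\psi=\phi-I(r/r_0)$ vanishes at $r_0$ and solves $\psi_r-\hat c\psi/r=q$, with $|\hat c-k\cos I(r/r_0)|\le k|\psi|$. The proof of Lemma~\ref{ode} and a continuity argument in $r$ give $\|\psi\|_H\lesssim\eta$.

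Hence $[\phi]$, as a function of $\log\la$, is $O(\eta)$ close in $C^1$ to $\int I(\la y/r_0)Z\,dy$, which has a positive derivative. This gives a unique root, and $\la=r_0(1+O(\eta))$. It is $C^2$ because $\phi_{tt}$ is continuous in $L^2$. Finally,
\begin{equation}\label{bracket}
\frac d{dt}[\psi]=[\psi_t]-\gamma[r\psi_r]
\end{equation}
for any $\psi$. So $[p]=\gamma[r\phi_r]=\gamma(1+O(\eta))$, and $|[p]|\lesssim\eta/\la$.
\end{proof}

We compare $\phi$ with a profile $\Phi(y,b)$. On functions of $(r,\la,b)$ we have $\partial_t=D+\dot b\,\partial_b$, where $D=-b\,\partial_\la$. Define
\[
P=D\Phi=\gamma y\Phi_y,\qquad Q=\Phi_r-\frac{k\sin\Phi}r,\qquad \cZ=DQ+Q_r,\qquad \cR=DP-\cT(\Phi).
\]
Then $(P,Q)$ satisfies \eqref{dirac} and \eqref{qeq} with $(\phi,\partial_t,F)$ replaced by $(\Phi,D,\cR)$. We use two profiles.

\smallskip
\emph{The basic profile} is $\Phi=I$. For it we set $\beta=b^2/\la$.

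\smallskip
\emph{The refined profile} is used only when $k\ge2$ and $0<b\le2\la/R$. Let $\sT_k$ be the Chebyshev polynomial of degree $k$. Then $\Theta(x)=2^{1-k}x^k\sT_k(1/x)$ is an even polynomial with $\Theta(0)=1$. We set
\[
\Phi=\pi-2\arctan w,\qquad w=\kappa(b)\,y^{-k}\Theta(by),\qquad \beta=b^{2k}/\la .
\]
The smooth even function $\kappa=1+O(b^2)$ is chosen by the implicit function theorem so that $[\Phi]=[I]$.

\begin{lemma}\label{profile}
For either profile, $|\Phi-I|+|rQ|\lesssim b^2$, $|P|\lesssim|\gamma|J$, $|rP|\lesssim|b|$, and
\[
\|Q\|+\|rDQ\|\lesssim|b|^{3/2},\qquad \|\partial_bQ\|+\|r\partial_b\cZ\|\lesssim|b|^{1/2},\qquad \|\cR\|+\|r\cR_r\|\lesssim\beta .
\]
\end{lemma}

\begin{proof}
For the basic profile, $P=\gamma J$, $Q=\cZ=0$ and $\cR=\gamma^2(J+yJ')$. The function $J+yJ'$ is $O(\by^{-2})$ for every $k\ge1$, as is its derivative $y\partial_y$. The claims follow.

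For the refined profile, write $w=\alpha\sT_k(x)$ with $x=\la/(br)$ and $\alpha=2^{1-k}\kappa b^k$. The identities
\[
(1-x^2)\sT_k''-x\sT_k'+k^2\sT_k=0,\qquad (1-x^2)(\sT_k')^2+k^2\sT_k^2=k^2
\]
say that $D^2w=\Delta_kw$ and $(Dw)^2-w_r^2+k^2w^2/r^2=k^2\alpha^2/r^2$. Therefore
\[
\cR=-\frac2{1+w^2}\Big\{D^2w-\Delta_kw-\frac{2w}{1+w^2}\Big((Dw)^2-w_r^2+\frac{k^2w^2}{r^2}\Big)\Big\}=\frac{4k^2\alpha^2w}{r^2(1+w^2)^2}.
\]
In the cone $by\le2$, so $|w|\lesssim y^{-k}$ and $1+w^2\approx1+y^{-2k}$. This gives the bounds on $\cR$ and $P$, and $|\Phi-I|\lesssim b^2\by^2J\lesssim b^2$. Moreover
\[
rQ=-\frac{2\kappa y^{-k}\,by\,\Theta'(by)}{1+w^2}=O(b^2y^2J).
\]
This bound is preserved by $y\partial_y$, by $b\partial_b$, and by $rD=by\cdot y\partial_y$. It remains to note that $\|y^2J/r\|\lesssim|\log b|^{1/2}$.
\end{proof}

For either profile we introduce the remainders
\[
\ep=\phi-\Phi,\qquad \tp=p-P,\qquad \tq=q-Q,\qquad \tc=c-k\cos\Phi,
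\]
\[
u=\tp+\tq,\qquad z=Lq-\cZ+\frac a2\tq .
\]
They satisfy $|\tc|\lesssim|\ep|\lesssim\eta$ and
\begin{align}
\ep_r-\frac{k(\sin\phi-\sin\Phi)}r&=\tq,\label{eeq}\\
u_r-\frac cru&=z-\frac a2\tq-\frac cr\tq+\frac{\tc}rP,\label{ueq}\\
\tp_t&=\tq_r+\frac{1+c}r\tq+\frac{\tc}rQ-\cR-\dot b\,\partial_bP+F .\label{peq}
\end{align}
Also $[\ep]=0$, and $[\tp]=\gamma[r\ep_r]$ by \eqref{bracket}. Lemma~\ref{ode} applies to both \eqref{eeq} and \eqref{ueq}.

From now on $W$ without an argument means $W(I)$. Thus $W\approx1$ if $k\ge2$, and $W\approx\by^{-2}$ if $k=1$. Let $\|\psi\|_*=\sup_{\rho\le R}\|\psi\|_{L^2((\rho/2,\rho),r\,dr)}$, and define
\[
\cE=\int_0^R(r^2z^2+\tq^2)\,dr,\qquad \cD_0=\|z\|^2+\|\sqrt W\tq/r\|^2+\tq(R)^2,
\]
\[
\cP=\|\tp/r\|_*+|\tp(R)|,\qquad \cD=\cD_0+\cP^2 .
\]

\begin{lemma}\label{coer}
For a trapped solution and either profile,
\begin{gather}
\la^{-1}\|\by^{-2}\ep/r\|+|[u]|\lesssim\sqrt{\cD_0},\label{c1}\\
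\|\ep/\sqrt r\|_\infty^2+\|\ep/r^{3/2}\|^2\lesssim\int_0^R\tq^2dr,\qquad
\|\sqrt r\,u\|_\infty^2+\int_0^R(\tp^2+r^2u_r^2)\,dr\lesssim\cE,\label{c2}\\
|\dot b|\lesssim\sqrt{\cD_0}+\|u/\by\|_\infty+\beta+\Gamma .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\nu=\la^{-1}\|\by^{-2}\tq\|$, so that $\nu^2\lesssim\min(\cD_0,\cE/\la)$. Lemma~\ref{ode} for \eqref{eeq} gives $\|\by^{-2}\ep\|_\infty+\|\by^{-2}\ep/r\|\lesssim\la\nu$. Then $|[u]|=|[\tq]+\gamma[r\ep_r]|\lesssim\nu$, which proves \eqref{c1}. For \eqref{c2}, use the weight $r^{-1/2}$ in \eqref{eeq}, and then the weight $r^{1/2}$ in \eqref{ueq}.

Differentiate $[\tp]=\gamma[r\ep_r]$ by \eqref{bracket}, using $\ep_t=\tp-\dot b\,\partial_b\Phi$ and $\la\dot\gamma=\dot b+b\gamma$. After moving all $r$-derivatives onto $Z$, we get
\[
\la|[\tp_t]|\lesssim\eta\big(|\dot b|+\nu+\|u/\by\|_\infty\big).
\]
On the other hand, \eqref{peq} gives $\la[\tp_t]=-\dot b(1+O(b^2))+O(\nu+\beta+\Gamma)$. This proves \eqref{c3}.
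\end{proof}

\section{Further estimates on $\la(t)$}

The following is our main estimate. Its proof occupies Section 6.

\begin{proposition}\label{key}
If $\eta$ is small, then for a trapped solution and either profile,
\begin{equation}\label{keyest}
\cE(t)+\int_{t_0}^t\cD\lesssim\cE(t_0)+\int_{t_0}^t(\beta^2+\Gamma^2).
\end{equation}
Moreover, at each time,
\begin{equation}\label{fixed}
\Big\|\frac{\tp}r\Big\|+\Big\|\frac{\ep}{r^2}\Big\|\lesssim\sqrt\cD\quad(k\ge2),\qquad
\Big\|\frac{\tp}{r\by}\Big\|+\Big\|\frac{1+c}rq\Big\|\lesssim\sqrt\cD\quad(k=1).
\end{equation}
\end{proposition}

In the rest of this section we use the basic profile, so $\tq=q$. We first correct $b$ in order to gain a small factor in \eqref{c3}.

\begin{lemma}\label{bM}
For $M\ge2$ with $2M\la\le R$ there is a function $b_M(t)$ such that
\begin{gather}
|b_M-b|\le C_M\min\big(\eta,\ \la\sqrt\cD,\ \sqrt{\la\cE}\big),\label{bM1}\\
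|\dot b_M|\le\Big(\frac C{\sqrt{\log M}}+C_M\big(|b|+\|\ep\|_{L^\infty(0,2M\la)}\big)\Big)(\sqrt\cD+\beta)+C\Gamma .\label{bM2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\xi=\la^{-1}\chi(y/M)J$ and $N_M=\int\chi(y/M)J^2y\,dy$. Then $\|\xi\|^2\le N_M$. Also $N_M\approx1$ if $k\ge2$, and $N_M\approx\log M$ if $k=1$. Put $\hat p=p$ if $k\ge2$ and $\hat p=p+q$ if $k=1$, and define $b_M=\langle\hat p,\xi\rangle/N_M$. Since $\langle P,\xi\rangle=bN_M$, \eqref{bM1} follows from \eqref{trap}, \eqref{fixed} and \eqref{c2}.

We have $\xi_t=\gamma(1+r\partial_r)\xi$, so
\[
\langle P,\xi_t\rangle=\frac\beta2\int y^2J^2\,\partial_y\big(\chi(y/M)\big)dy=O(M^{2-2k}\beta),\qquad
|\langle\hat p-P,\xi_t\rangle|\le C_M|b|\sqrt\cD .
\]
If $k\ge2$, then $\langle p_t,\xi\rangle=-\langle q,A\xi\rangle+O(\Gamma)$, and
\[
A\xi=\la^{-1}J\,\partial_r\big(\chi(y/M)\big)-\tc\,\xi/r,\qquad \|rA\xi\|\lesssim M^{1-k}+\|\ep\|_{L^\infty(0,2M\la)} .
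\]
If $k=1$, then $\hat p_t=z-aq/2+(1+c)q/r+F$. So $|\langle\hat p_t,\xi\rangle|\lesssim\sqrt{N_M}(\sqrt\cD+\Gamma)$ by \eqref{fixed}. Dividing by $N_M$ gives \eqref{bM2} in both cases.
\end{proof}

\begin{lemma}\label{mono}
There are positive constants $M_0,c_1,C_1$ such that, for all small $\eta$, the function $B=b_{M_0}^3/\la$ satisfies $|\dot B|\lesssim\cD+\beta^2+\Gamma^2$ and
\begin{equation}\label{monoest}
B(t)\ge B(t_0)-C_1\Big(\cE(t_0)+\int_{t_0}^t\Gamma^2\Big)+c_1\Big(\cE(t)+\int_{t_0}^t(\cD+\beta^2)\Big).
\end{equation}
Moreover, $|b-b_{M_0}|\le\frac12b_{M_0}$ whenever $B\ge\frac12c_1\cE$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose $M=M_0$ large and then $\eta$ small. By Lemma~\ref{bM},
\[
(b_M-b)^2/\la\le\delta\sqrt\cD,\qquad |\dot b_M|\le\delta(\sqrt\cD+\beta)+C\Gamma .
\]
Now $\dot B=b_M^3b/\la^2+3b_M^2\dot b_M/\la$ and $b_M^3b\ge\frac12b^4-C(b_M-b)^4$. For small $\delta$ this gives the bound on $|\dot B|$, and
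\[
\dot B\ge\tfrac14\beta^2-C\delta\cD-C\Gamma^2,
\]
with $C$ independent of $\delta$. Integrate, use \eqref{keyest}, and fix $\delta$ small. This proves \eqref{monoest}. If $B\ge\frac12c_1\cE$, then \eqref{bM1} gives $|b-b_{M_0}|\lesssim b_{M_0}^{3/2}\lesssim\sqrt\eta\,b_{M_0}$.
\end{proof}

Now suppose that $T<\infty$ and $N=1$. By Proposition~\ref{quant}, for every small $\eta$ the solution is eventually trapped in the cone with $T_1=T$. Lemma~\ref{scale} then gives \eqref{conv} and
\begin{equation}\label{soft}
\la/\tau+|b|+\|\ep\|_{L^\infty(0,\tau)}\to0 .
\end{equation}
We fix $\eta$ small once and for all. Choose $t_0$ close to $T$, and then $T_1>T$ close to $T$. By \eqref{flux} and \eqref{K}, $\|p\|+\|q\|<\eta/4$ in this larger cone on $[t_0,T)$. The proof of Lemma~\ref{scale} shows that $\phi(\eta R)>\pi/2$. So the solution is trapped there, with strict inequalities and the same $\la$. We call this the \emph{wide cone}.

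\begin{proposition}\label{dich}
Suppose that $T<\infty$ and $N=1$. Then one of the following holds in the wide cone, with constants that may depend on the solution.

{\rm(I)} We have $\int^T\beta^2=\infty$. Near $T$, $b>0$ and
\begin{equation}\label{slow}
\gamma\tau\to1,\qquad \cE\lesssim\frac{b^2}\tau,\qquad
\Big|\log\frac{b(t')}{b(t)}\Big|\le o(1)\Big(1+\log\frac{T-t}{T-t'}\Big),
\end{equation}
where $o(1)\to0$ as $t\to T$, uniformly in $t'\in[t,T)$. In particular $b=\tau^{o(1)}$.

{\rm(II)} We have $k=1$ and $\la=o(\tau^{3/2})$.
\end{proposition}

\begin{proof}
Let $\cS(t)=1+\int_{t_0}^t(\cD+\beta^2+\Gamma^2)$.

\emph{Step 1: $\cS$ is unbounded.} Then $\int^T\beta^2=\infty$ by \eqref{keyest}. Near $T$, Lemma~\ref{mono} gives $B\approx\cS$, $B\ge\frac12c_1\cE$ and $b\approx b_{M_0}>0$. Thus $\cE\lesssim b^3/\la\approx\cS$, and $b_M/b\to1$ for every $M$ by \eqref{bM1}.

Since $1/b\approx\beta/\cS$, \eqref{bM2} and \eqref{soft} show the following. For each $\delta>0$ there is $M$ such that, near $T$,
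\[
\Big|\frac d{dt}\log b_M\Big|\le\delta\frac{\dot\cS}\cS+C_\delta\Gamma^2 .
\]
Integrate from $t$ to $t'$, use $\log\cS=3\log b-\log\la+O(1)$, and absorb the term in $\log b$. We obtain
\[
\Big|\log\frac{b(t')}{b(t)}\Big|\le o(1)\Big(1+\log\frac{\la(t)}{\la(t')}\Big).
\]
Taking $\la$ as the variable of integration, dominated convergence gives
\[
\tau=\int_0^{\la(t)}\frac{d\la}b=(1+o(1))\frac{\la(t)}{b(t)} .
\]
This proves (I).

\emph{Step 2: $\cS$ is bounded.} Since $\beta^2=16(\frac d{dt}\sqrt\la)^4$, H\"older's inequality gives $\la=o(\tau^{3/2})$. It remains to exclude this case for $k\ge2$.

Let $\ell=\log(1/\la)$ and $d=\cD+\Gamma^2$. Then $\dot\ell=\gamma$, $d\ge1$, and $d$ is integrable. Fix $r_1<(T_1-T)/2$, and put
\[
\xi=\la^{-2}\chi(r/r_1)J,\qquad N_\infty=\int_0^\infty J^2y\,dy,\qquad \hat\gamma=\langle p,\xi\rangle/N_\infty .
\]
Then $\xi_t=\gamma\la^{-2}\chi(r/r_1)(2J+yJ')$. Since $k\ge2$,
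\[
\|r\xi\|\lesssim\sqrt\ell,\qquad \|r\xi_t\|\lesssim|\gamma|\sqrt\ell,\qquad r^2\xi\lesssim1,
\]
\[
\langle P,\xi\rangle=\gamma(N_\infty+O(\la^2)),\qquad \langle P,\xi_t\rangle=\gamma^2(N_\infty+O(\la^2)).
\]
By \eqref{fixed}, $|\langle q,A\xi\rangle|\lesssim1+\|q/r\|\|\ep/r^2\|\lesssim d$ and $|\langle F,\xi\rangle|\lesssim|\gamma|+\sqrt{\ell d}$. Hence, near $T$,
\begin{equation}\label{ricc}
|\hat\gamma-\gamma|\lesssim\sqrt{\ell d},\qquad \frac{d\hat\gamma}{dt}\ge\frac9{10}\gamma^2-C\ell d,\qquad |\gamma\hat\gamma|\le\frac98\gamma^2+C\ell d .
\end{equation}
It follows that $\frac d{dt}(\hat\gamma/\ell)\ge\gamma^2/(2\ell)-Cd$. We have $\int^T\gamma^2/\ell=\infty$, because $\sqrt\ell\to\infty$ in finite time. So $\hat\gamma/\ell\to\infty$.

Now \eqref{ricc} gives $\frac d{dt}\log\hat\gamma\ge\frac45\dot\ell-Cd$, and so $\hat\gamma\gtrsim\la^{-4/5}$. At each time, either $\gamma\ge\hat\gamma/2$ and $\beta^2=\gamma^4\la^2\gtrsim\la^{-6/5}$, or $d\gtrsim\la^{-8/5}/\ell$. In both cases $\dot\cS\gtrsim1/\la\ge1/\tau$. This contradicts the boundedness of $\cS$.
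\end{proof}

\section{Proof of Proposition \ref{key}}

Apply \eqref{factor} to \eqref{qeq} and to the same equation for the profile, and subtract. We find that $(\psi,z)=(\tq,z)$ satisfies \eqref{first} with $W=W(I)$ and
\begin{align*}
G_1&=-\frac a2\tq-\dot b\,\partial_bQ,\\
G_2&=k\sin\phi\,(p^2-q^2)-k\sin\Phi\,(P^2-Q^2)-(r\cR_r-k\cos\Phi\,\cR)\\
&\quad+\frac{W-W(\phi)}r\tq-\frac{2\tc}rQ-\dot b\,\partial_b\Big(r\cZ+\frac Q2\Big)+G_0 .
\end{align*}
Here $G_0=rAF+r\Lb h-h/2$ with $h=a\tq/2$. Since $Ap=q_t$, the terms in $\tq_t$ cancel, and
\[
G_0=-rA(mf)-raQ_t-\frac a4\tq-\frac{ra}2(z+G_1)+ra'\Big(\frac12(p-\phi_r)\tq-p\phi_r\Big).
\]
In the last term, substitute $r\phi_r=rq+k\sin\phi$ and use $\frac12(p-q)q-pq=-\frac12q(u+P+Q)$. This bounds that term by
\begin{equation}\label{visc}
C|\sin\phi|\big(r|qu|+|p|+|q|+|Q|\big).
\end{equation}
We also have
\begin{equation}\label{LW}
rLW=-2J^2(1+by)\le2|b|yJ^2\lesssim\eta/\by .
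\end{equation}
The energy in Lemma~\ref{weighted} is comparable to $\cE$, and the other two terms on its left side are together comparable to $\cD_0$.

\paragraph{The case $k\ge2$.} Apply Lemma~\ref{ode} to \eqref{eeq} with the weight $1/r$, and then to \eqref{ueq} with the weight $1$. This gives
\[
\|\ep/r^2\|+\|u\|_H\lesssim\sqrt{\cD_0}.
\]
Hence $\cD\approx\cD_0$, \eqref{fixed} holds, and $|\dot b|\lesssim\sqrt\cD+\beta+\Gamma$. The first two terms of $G_2$ add up to
\[
k(\sin\phi-\sin\Phi)(P^2-Q^2)+k\sin\phi\,\big(2P\tp-2Q\tq+(\tp-\tq)u\big).
\]
Since $|rP|+|rQ|+\|\tp\|+\|\tq\|\lesssim\eta$, the norm of this expression is at most
\[
C\eta\big(\|\ep/r^2\|+\|\tp/r\|+\|\tq/r\|+\|u\|_\infty\big)\lesssim\eta\sqrt\cD .
\]
The other terms are covered by Lemma~\ref{profile}, \eqref{visc}, $|W-W(\phi)|\lesssim\eta$ and $r\le\eta$. Altogether
\[
\|G_1\|+\|G_2\|\lesssim\sqrt{\eta\cD}+\beta+\Gamma .
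\]
By \eqref{LW}, the right side in Lemma~\ref{weighted} is at most $C\sqrt\eta\,\cD+C\sqrt\cD(\beta+\Gamma)$. This proves \eqref{keyest}.

\paragraph{The case $k=1$.} Here $\Phi=I$ and $\tq=q$. The norm $\|q/r\|$ is no longer controlled, and $\cP$ needs a separate estimate.

\emph{Step 1: bounds at a fixed time.} Let
\[
\cU=\|u_r\|_*+\sqrt\cD,\qquad \rho=\min(R,\eta/\cU),\qquad \mu_0=\min\big(1,(r/\rho)^{1/4}\big).
\]
The oscillation of $u$ on each dyadic interval is $O(\cU)$. Also $|u(R)|\lesssim\cU$ and $\|\tp\|_*+\|q\|_*\lesssim\eta$. Hence $|u|\lesssim\cU$ on $[\rho,R]$, and $|u|\lesssim\cU\log(2+\rho/r)$ everywhere.

We sum over dyadic intervals. For $r<\rho$ we use this bound and $\|\tp/r\|_*\le\cU$. For $r>\rho$ we use $\|\tp\|_*+\|q\|_*\lesssim\eta$. The result is
\[
\int_0^Rq^2dr\lesssim\rho\,\cU^2,\qquad \|\mu_0u\|_\infty+\|\mu_0\tp/r\|+\|\mu_0q/r\|\lesssim\cU .
\]
In particular $\|q\|\lesssim\eta\,\cU$. By \eqref{c2}, $|\ep|\lesssim\eta\mu_0^2$ and $\|\ep^2/r^2\|\lesssim\eta\,\cU$. Since $|\tc|\lesssim|\ep|J+\ep^2$, \eqref{c1} gives
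\[
\|\tc P/r\|\lesssim|\gamma|\,\|\by^{-2}\ep/r\|+|b|\,\|\ep^2/r^2\|\lesssim\eta\,\cU .
\]
Now \eqref{ueq} shows that $\|u_r\|_*\lesssim\sqrt\cD+\eta\,\cU$, so $\cU\lesssim\sqrt\cD$. Lemma~\ref{ode} with the weight $1/\by$ then gives
\begin{equation}\label{uloc}
\|u/\by\|_\infty+\|u/(r\by)\|\lesssim\sqrt{\cD_0}+\eta\sqrt\cD .
\end{equation}
Hence also $|u|\lesssim\sqrt\cD\log(2+y)$. With $\mu=\mu_0+\by^{-1/2}$, we conclude that
\begin{equation}\label{mu}
\|\mu u\|_\infty+\|\mu\tp/r\|+\|\mu q/r\|\lesssim\sqrt\cD,\qquad |\ep|+r\lesssim\eta\mu^2,\qquad |\sin\phi|\lesssim\mu^2 .
\end{equation}
Since $1+c\lesssim\by^{-2}+\ep^2$, this proves \eqref{fixed}.

\emph{Step 2: the weighted identity.} The two profile terms in the first line of $G_2$ cancel, because $Q=0$. We write
\[
p^2-q^2=P^2+P(\tp-q)+(p-q)u
\]
and note that $\|P^2\|\lesssim\beta$. Then \eqref{mu} and \eqref{visc} give
\[
\|G_1/\mu\|+\|G_2/\mu\|\lesssim\eta\sqrt\cD+\beta+\Gamma .
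\]
By Lemma~\ref{weighted}, \eqref{LW} and \eqref{mu},
\begin{equation}\label{D0}
\cE(t)+\int_{t_0}^t\cD_0\lesssim\cE(t_0)+\int_{t_0}^t\big(\eta\cD+\sqrt\cD(\beta+\Gamma)\big).
\end{equation}

\emph{Step 3: transport of $\tp$.} Equations \eqref{ueq} and \eqref{peq} give
\[
L(r\tp)=rh-\dot b\,yJ,\qquad h=z-\frac a2q+\frac{1+c}ru+\frac{\tc}rP-\cR+F .
\]
By Step 1 and \eqref{c3},
\[
\|h\|+|\dot b|\lesssim\sqrt{\cD_0}+\eta\sqrt\cD+\beta+\Gamma .
\]
Split $\tp=p_1+p_2$, where $L(rp_2)=-\dot b\,yJ$ and $rp_2$ vanishes on $r=0$ and on $t=t_0$. We have $0\le yJ\le2$. Integration along outgoing rays therefore bounds $\|p_2\|_\infty$, on $[t_0,t]$, by a multiple of the Hardy--Littlewood maximal function of $\dot b\,\mathbf 1_{[t_0,t]}$. The other part satisfies $Lp_1+p_1/r=h$, so
\[
\frac d{dt}\int_0^Rp_1^2\,dr+2\|p_1/r\|^2+2p_1(R)^2=2\langle p_1/r,h\rangle .
\]
By \eqref{c2} and the maximal theorem in $L^2$,
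\[
\int_{t_0}^t\cP^2\lesssim\cE(t_0)+\int_{t_0}^t\big(\cD_0+\eta^2\cD+\beta^2+\Gamma^2\big).
\]
Adding a small multiple of this inequality to \eqref{D0} proves \eqref{keyest}. \qed

\section{Blowup and its rate}

\subsection{Existence and stability}

\begin{lemma}\label{crit}
Let $K$ be as in \eqref{K}, and let $R_*>0$. There is $\la_*=\la_*(K,R_*)>0$ with the following property. Suppose that the solution is trapped on $[t_0,t_1]$, that at time $t_1$
\[
R\ge R_*,\qquad \|p\|+\|q\|<\eta/4,\qquad \la<\la_*,
\]
and that, for the basic profile,
\[
B(t_0)+c_1\int_{t_0}^{t_1}\beta^2>1+C_1(\cE(t_0)+K).
\]
Then $T<T_1$, $N=1$, and case {\rm(I)} of Proposition~\ref{dich} holds.
\end{lemma}

\begin{proof}
As long as the solution stays trapped after $t_1$, Lemma~\ref{mono} gives $B\ge1+c_1\cE$. Hence $b\ge\frac12\la^{1/3}$, that is, $\frac d{dt}\la^{2/3}\le-\frac13$. This can last for a time at most $3\la_*^{2/3}$.

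Take $\la_*$ small. During that time $R\ge R_*/2$, and \eqref{flux} gives $\|p\|+\|q\|<\eta$. Also $\phi(\eta R)\ge I(\eta R/\la)-C\eta>\pi/2$. So the solution remains trapped up to $T$, and $T\le t_1+3\la_*^{2/3}<T_1$. By \eqref{bog}, $N=1$. Finally $\la^{2/3}\ge\tau/3$, which excludes case (II).
\end{proof}

For the data \eqref{data}, take $t_0=t_1=0$ and $T_1=\eta$. Then $\la(0)=\la_0$, $\cE(0)=0$ and $B(0)=\la_0^{-1/4}$, while $K$ stays bounded as $\la_0\to0$. So Lemma~\ref{crit} applies for small $\la_0$.

Next, take any solution with $N=1$ in case (I). In its wide cone, the hypotheses of Lemma~\ref{crit} hold with strict inequalities when $t_1$ is close to $T$. Here $R_*=T_1-T$, and $K$ can be chosen uniformly for nearby data. By continuous dependence on $[0,t_1]$, the hypotheses also hold for nearby data. So case (I) defines an open set.

In case (I), \eqref{c2} and \eqref{slow} give
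\[
\int_0^M\tau^2\tp(\la y)^2\,y\,dy\lesssim M\tau^2\cE/\la\lesssim Mb\to0 .
\]
Thus $\tau p(\la y,t)\to J(y)$ in $L^2_{\rm loc}$. Since $\gamma_1>0$, the function $m$ is not identically zero, and so $\|mp\|_\infty\gtrsim1/\tau$. We have $v_r=f/\sg-mp$, and $\|f\|_\infty$ is integrable by \eqref{K}. This proves the assertion on the vorticity.

To finish the proof of Theorem~\ref{detail}, it remains to show that case (I) implies \eqref{rate}. From here on, constants may depend on the solution. We write $s=|\log\tau|$ and $t_n=T-e^{-n}$. By \eqref{slow}, $b/b(t_n)\to1$ on $[t_n,t_{n+1}]$, and $\tau$ is smaller than any power of $b$.

\subsection{The rate for $k\ge2$}

We work in the cone $R=\tau$. Since $\gamma\tau\to1$, the refined profile is admissible near $T$, and $\beta\approx b^{2k-1}/\tau$. Proposition~\ref{key} and \eqref{slow} give
\begin{equation}\label{fine}
\cE(t)+\int_{t_0}^t\cD\lesssim b^{4k-2}/\tau .
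\end{equation}
By \eqref{c2}, $\|\tp\|^2+\|\tq\|^2\lesssim b^{4k-2}$. Lemma~\ref{profile} and dominated convergence then show that
\[
e(t):=\|p\|^2+\|q\|^2=(1+o(1))N_\infty b^2,
\]
where
\[
N_\infty=\int_0^\infty J^2y\,dy=2k\int_0^\infty\frac{x^{1/k}}{(1+x)^2}\,dx=\frac{2\pi}{\sin(\pi/k)} .
\]
In the notation of the proof of Lemma~\ref{profile},
\[
r(P-Q)=\frac{2\alpha}{1+w^2}\big((1-x)\sT_k'(x)+k\sT_k(x)\big).
\]
On $r=\tau$ we have $x=1/(\gamma\tau)\to1$, so this equals $(1+o(1))2^{2-k}kb^k$. The remainders contribute less to the flux. Indeed, by \eqref{fine},
\[
\int_{t_n}^{t_{n+1}}\tau(\tp-\tq)^2\big|_{r=\tau}\,dt\lesssim b(t_n)^{4k-2}=o\big(b(t_n)^{2k}\big).
\]
The forcing term in \eqref{flux} contributes $O(e^{-n})$. Therefore
\[
e(t_n)-e(t_{n+1})=(1+o(1))\,4^{2-k}k^2N_\infty^{-k}\,e(t_n)^k .
\]
So the increments of $e(t_n)^{1-k}$ converge to $(k-1)4^{2-k}k^2N_\infty^{-k}$. It follows that
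\[
b^{2-2k}=(1+o(1))\,\frac{(k-1)4^{2-k}k^2}{N_\infty}\,s .
\]
Since $\la=(1+o(1))b\tau$, this is \eqref{rate}.

\subsection{The rate for $k=1$}

We use the basic profile in the wide cone. Let
\[
j=yJ=\frac{2y^2}{1+y^2},\qquad \omega=(\tau^2-r^2)_+^{-1/2},\qquad \ell=\log\frac\tau\la,\qquad
\cM=\int_0^\tau j\,\omega\,(\tau p+rq)\,dr .
\]

\begin{lemma}\label{M1}
We have $\cM=4b\big(\ell+\log2-\frac12+o(1)\big)$.
\end{lemma}

\begin{proof}
The contribution of $P$ is
\[
b\int_0^{e^\ell}\frac{yJ^2\,dy}{\sqrt{1-e^{-2\ell}y^2}} .
\]
Split this integral at $Y=e^{\ell/2}$. The two parts are $4\log Y-2+o(1)$ and $4\log(2e^\ell/Y)+o(1)$. This gives the stated value, so we must show that $(\tp,q)$ contributes $o(b)$.

Take any sequence $\tau_i\to0$, and let $b_i=b(T-\tau_i)$. Define
\[
(p_i,q_i)(r,t)=\frac{\tau_i}{b_i}(\tp,q)(\tau_ir,T+\tau_it),\qquad u_i=p_i+q_i .
\]
The domains exhaust $\{r>0,\ t<0\}$. By \eqref{c2} and \eqref{slow},
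\begin{equation}\label{resc}
\limsup_{i\to\infty}\Big(\|\sqrt r\,u_i\|_\infty^2+\int\big(p_i^2+q_i^2+r^2(\partial_ru_i)^2\big)dr\Big)\le\frac C{|t|},
\end{equation}
locally uniformly in $t$.

Under this rescaling $P\to2/r$ and $c\to-1$ locally uniformly, and the forcing in \eqref{dirac} has norm $O(\tau_i/b_i)\to0$. Equations \eqref{dirac} give weak equicontinuity in time. So a subsequence of $(p_i,q_i)$ converges weakly in $L^2_{\rm loc}$, at every time, to a pair $(p_*,q_*)$. This pair obeys the bound \eqref{resc} and solves
\[
\partial_tq_*=\partial_rp_*+p_*/r,\qquad \partial_tp_*=\partial_rq_* .
\]
Here we used that $(2/r,0)$ solves the same linear system.

We claim that $(p_*,q_*)=0$. After mollifying in time, we may assume that $\partial_tp_*,\partial_tq_*\in L^2(dr)$. Since $p_*\in L^2(dr)$, we have $rp_*=\int_0^rr'\partial_tq_*\,dr'$, so $p_*=O(\sqrt r)$. Also $Lp_*=\partial_r(p_*+q_*)$ and $\Box p_*+p_*/r^2=0$. Thus Lemma~\ref{weighted} applies in every backward cone, with $\psi=p_*$, $z=Lp_*$, $W=1$ and $G_1=G_2=0$. Its energy is nonincreasing, and it tends to zero as $t\to-\infty$ by \eqref{resc}. Hence $p_*=0$. Then $\partial_rq_*=0$, and so $q_*=0$.

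At $t=-1$ we now have $q_i\rightharpoonup0$ in $L^2((0,1),dr)$. Moreover $u_i\to0$ locally uniformly, with $|u_i|\lesssim r^{-1/2}$. Since $j\to2$ boundedly,
\[
\int_0^1j\,\frac{u_i-(1-r)q_i}{\sqrt{1-r^2}}\,dr\to0 .
\]
This integral is $b_i^{-1}$ times the contribution in question.
\end{proof}

\begin{lemma}\label{M2}
We have $\cM_s=2b(\ell_s-1+\varrho)$, where $\int_n^{n+1}|\varrho|\,ds\lesssim b(t_n)^{1/2}$.
\end{lemma}

\begin{proof}
In the sense of distributions, $(\tau\omega)_t=r\omega_r$ and $(\tau\omega)_r=r\omega_t$. Also $rj_r=(1+\cos I)j=J^2$ and $j_t=\gamma J^2$. So \eqref{dirac} and an integration by parts give
\begin{equation}\label{Mdot}
\dot\cM=\int_0^\tau\omega\Big\{J^2\big((\gamma\tau-2)p+\gamma rq\big)+j\tc\Big(\frac\tau rq-p\Big)+j\tau F\Big\}dr .
\end{equation}
To justify this, mollify the pair $(\tau\omega,\omega)$ in time, which preserves both identities. We can pass to the limit because $p,q$ are bounded and $F\in L^2_tL^\infty_r$ on compact time intervals.

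By \eqref{c2} and \eqref{slow}, $|\tc|\lesssim J\sqrt{r\cE}+r\cE$ and $\cE\lesssim b^2/\tau$. Also $|F|\lesssim|p|+\Gamma$.

In the region $r\le\tau/2$ we have $\tau\omega=1+O(r^2/\tau^2)$. Since $\int_0^\infty J^3dy=2$,
\[
\int_0^{\tau/2}\omega J^2P\,dr=\frac b\tau(2+O(b)).
\]
By the Cauchy--Schwarz inequality, the other terms containing $J^2$ are $O(\sqrt{\la\cE}/\tau)=O(b^{3/2}/\tau)$. The terms containing $\tc$ are $O(b^2/\tau)$, and the forcing term is $O(1+\tau\Gamma)$.

In the region $r\ge\tau/2$ we have $|p+q|\lesssim1/\tau$. The braces in \eqref{Mdot} are therefore bounded by $Cb^2(\tau^{-1}+|p-q|)+C\tau\Gamma$. By \eqref{flux}, $\int r(p-q)^2dt$ is uniformly bounded along incoming rays. Hence $\int|p-q|\,dt\lesssim1$ along the part of each ray $\tau-r=x$ on which $r\ge\tau/2$ and $t\in[t_n,t_{n+1}]$. On that part $\omega\approx(xe^{-n})^{-1/2}$, whose integral over $0<x<e^{-n}$ is bounded. So this region contributes $O(b^2)$ in $L^1(t_n,t_{n+1})$.

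Since $\ell_s=\gamma\tau-1$, the lemma follows.
\end{proof}

Define the large number $\Lambda(s)$ by $\cM=4\Lambda e^{-\Lambda}$. Since $b=(1+o(1))e^{-\ell}$, Lemma~\ref{M1} gives $\Lambda=\ell+o(1)$. The two lemmas together give
\[
\Big(1-\frac1\Lambda\Big)\Lambda_s=\frac{1-\ell_s-\varrho}{2\big(\Lambda+\log2-\frac12+o(1)\big)} .
\]
With $Y=\Lambda+\log2-\frac32$, this reads
\[
(Y^2)_s=(1-\ell_s-\varrho)\big(1+o(1/\ell)\big).
\]
We have $\ell_s\to0$ and $b^{1/2}=o(1/\ell)$. So the increment of $Y^2+\ell$ over $[n,n+1]$ is $1+o(1/\ell)$. Summing gives first $\ell/\sqrt s\to1$, and then $Y^2+\ell=s+o(\sqrt s)$. Since $\ell=Y+O(1)$, we get $Y+\frac12=\sqrt s+o(1)$, that is,
\[
\log\frac\tau\la=\sqrt s+1-\log2+o(1).
\]
This is \eqref{rate}. The proof of Theorem~\ref{detail} is complete. \qed

\appendix

\section{Derivation of the Poiseuille system}\label{appA}

Let $k=1$. In cylindrical coordinates $\bd=\sin\phi\,e_r+\cos\phi\,e_z$. Put $\bd^\perp=\cos\phi\,e_r-\sin\phi\,e_z$. The convection terms vanish, and
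\[
\bD=\frac{v_r}2(e_z\otimes e_r+e_r\otimes e_z),\qquad
\boldsymbol\omega=\frac{v_r}2(e_z\otimes e_r-e_r\otimes e_z),\qquad
\bN=\Big(\phi_t+\frac{v_r}2\Big)\bd^\perp .
\]
Thus $\bD\bd=\frac12v_r(\cos\phi\,e_r+\sin\phi\,e_z)$ and $\bd^\perp\cdot\bD\bd=\frac12v_r\cos2\phi$. The director equation has no $e_\theta$ component. Its $\bd$ component determines $\gamma_0$, and its $\bd^\perp$ component is the second equation of \eqref{sys}.

Since $\mu_3\cos^2\phi-\mu_2\sin^2\phi=\sh$, we find $e_z\cdot\sigma e_r=\sg v_r+\sh\phi_t$. So the axial momentum equation is the first equation of \eqref{sys}. The horizontal force is a function of $(r,t)$ times $e_r$, and it is balanced by the pressure.

\section{Quantization of the concentrated energy}\label{appB}

We prove Proposition~\ref{quant}. Steps 1--3 adapt the wave map arguments of \cite{CT,ST,St,CKLS,JK} to a forcing that is bounded in $L^2$; see also \cite{CHXZ}. The multiplier $\sin2\phi$ is that of Jia and Kenig \cite{JK}.

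\paragraph{Step 1: no energy at the self-similar scale.} Let
\[
\cA_\pm=\sqrt r\,\Big((p\pm\phi_r)^2+\frac{k^2\sin^2\phi}{r^2}\Big)^{1/2}.
\]
Equation \eqref{pf} gives
\[
\Lb(\cA_+^2)+L(\cA_-^2)=4rpF,\qquad
|\Lb\cA_+|\lesssim\frac{\cA_-}r+\sqrt r|F|,\qquad
|L\cA_-|\lesssim\frac{\cA_+}r+\sqrt r|F| .
\]
By the first identity, $\int_0^\tau\mathrm e\,r\,dr$ has a limit, and $\cA_-$ is square integrable along $r=\tau$.

Use the coordinates $x=\tau-r$ and $x'=\tau+r$. Fix $\theta\in(0,1)$ and a small $x_0$. For a time $t$ near $T$, consider the rectangle
\[
0\le x\le x_1:=(1-\theta)(T-t),\qquad x_2:=(1+\theta)(T-t)\le x'\le x_0 .
\]
On it $r\gtrsim x'$. Let $\mathfrak a(x')$ and $\mathfrak f(x')$ be the norms of $\cA_+$ and $\sqrt rF$ in $L^2((0,x_1),dx)$. Integrate the inequality for $\cA_-$ from $x=0$, and insert the result in the inequality for $\cA_+$. This gives
\[
\Big|\frac{d\mathfrak a}{dx'}\Big|\lesssim\frac{\sqrt{x_1}}{x'}\cA_-(0,x')+\frac{x_1}{(x')^2}\mathfrak a+\mathfrak f .
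\]
By \eqref{K}, $\int\mathfrak f^2dx'\lesssim x_0$. So Gronwall's inequality yields
\[
\mathfrak a(x_2)\lesssim\mathfrak a(x_0)+\|\cA_-(0,\cdot)\|_{L^2((0,x_0),dx')}+x_0 .
\]
Letting $t\to T$ and then $x_0\to0$, we see that $\mathfrak a(x_2)\to0$. The energy identity on the characteristic triangle with base $[\theta\tau,\tau]\times\{t\}$ now gives
\begin{equation}\label{ss}
\int_{\theta\tau}^\tau\mathrm e\,r\,dr\to0,\qquad\text{and hence}\qquad \sup_{\theta\tau\le r\le\tau}|\sin\phi|\to0 .
\end{equation}

\paragraph{Step 2: good times.} Define the bounded functions
\[
K_1(t)=\int_0^\tau p^2r\,dr,\qquad K_2(t)=\int_0^\tau\Big(2\cos2\phi\,\phi_r^2+\frac{k^2\sin^22\phi}{2r^2}\Big)r\,dr .
\]
We integrate the identities
\begin{align*}
(2r^2p\phi_r)_t&=\big(r^2(p^2+\phi_r^2)-k^2\sin^2\phi\big)_r-2rp^2+2r^2\phi_rF,\\
(rp\sin2\phi)_t&=(r\phi_r\sin2\phi)_r+2r\cos2\phi\,(p^2-\phi_r^2)-\frac{k^2\sin^22\phi}{2r}+rF\sin2\phi
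\end{align*}
against $\chi(2r/\tau)$. By \eqref{ss}, the cutoff errors are $o(1)$, and the integrals of the quantities under $\partial_t$ are $o(\tau)$. Hence $\int_t^TK_1=o(\tau)$, and then $\int_t^TK_2=o(\tau)$.

By the weak $(1,1)$ inequality, the maximal function of $K_1\mathbf 1_{(t,T)}$ is $o(1)$ outside a set of measure $o(\tau)$. The mean of $K_2$ over the rest of the middle third of $(t,T)$ is also $o(1)$. So there are times $t_i\to T$ such that, with $\tau_i=T-t_i$,
\begin{equation}\label{good}
\sup_{0<\delta<\tau_i/2}\frac1\delta\int_{t_i-\delta}^{t_i+\delta}K_1\to0,\qquad \limsup K_2(t_i)\le0 .
\end{equation}
In particular $K_1(t_i)\to0$.

\paragraph{Step 3: bubbles.} Suppose that $\rho_i\le\tau_i$ and $|\sin\phi(\rho_i,t_i)|\ge\frac12$. By \eqref{ss}, $\rho_i/\tau_i\to0$. By the energy bound, the functions $\phi_i(r,t)=\phi(\rho_ir,t_i+\rho_it)$ are bounded and locally equicontinuous in $r>0$. By \eqref{good}, $\partial_t\phi_i\to0$ in $L^2_{\rm loc}$, and the rescaled forcing tends to zero. So a subsequence converges to a nonconstant stationary solution $\phi_\infty$ of finite energy.

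Such a solution satisfies $r^2(\partial_r\phi_\infty)^2=k^2\sin^2\phi_\infty$. It is therefore a multiple of $\pi$ plus or minus a rescaling of $I$. Its energy $\int\mathrm e\,r\,dr$ is $4k$. Testing its equation with $\sin2\phi_\infty$ shows that its $K_2$ integral over $(0,\infty)$ vanishes.

Testing the equation for $\phi_i$ with a cutoff times $\phi_i-\phi_\infty$ gives convergence in $H^1_{\rm loc}$ of space-time. The localized energies are uniformly Lipschitz in time, so they converge at $t=0$ as well. Thus $\phi_i(\cdot,0)\to\phi_\infty$ in $H^1_{\rm loc}(0,\infty)$.

Passing to subsequences, we extract such scales $\rho_i^1,\dots,\rho_i^N$, whose mutual ratios tend to $0$ or $\infty$, until no more can be added. Each carries energy $4k$, so the process stops at a finite $N\ge0$. For large $M$ and $i$, we then have $|\sin\phi(r,t_i)|<\frac12$ on the part of $(0,\tau_i)$ outside $\bigcup_l[\rho_i^l/M,M\rho_i^l]$. There the integrand of $K_2$ is at least $\mathrm e-p^2$. By \eqref{good}, the energy of this part tends to zero as $i\to\infty$ and then $M\to\infty$. Hence
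\[
\int_0^\tau\mathrm e\,r\,dr\to4kN .
\]
By \eqref{ss} and continuity, $\phi(\theta\tau,t)\to N'\pi$ for an integer $N'$ independent of $\theta$. Each bubble changes $\phi$ by $\pm\pi$, so $N'$ is a sum of $N$ signs.

\paragraph{Step 4: $N\ge1$.} Suppose that $N=0$, and let $\eta$ be small. By the energy identity there are $t_0<T<T_1$ such that $R\le\eta$ and $\int_0^R\mathrm e\,r\,dr\le\eta^2$ on $[t_0,T)$. In this cone $|\phi|\lesssim\eta$.

We have $\Box p+k^2\cos2\phi\,p/r^2=F_t$. Take $\psi=p$, $h=mf+ap/2$ and $z=Lp+h$ in \eqref{factor}. Then \eqref{first} holds with $W=k^2$, $G_1=-h$ and
\[
G_2=\frac{2k^2\sin^2\phi}rp-\frac h2-r(mf)_r-\frac r2\big(aLp+a'pL\phi\big).
\]
Integrating $\partial_r(rL\phi)=r(Lp-F)+k^2\sin2\phi/(2r)$ on dyadic intervals gives $\|rL\phi\|_\infty\lesssim\|z\|+\Gamma$ in the cone. So, in the cone,
\[
\|G_1\|+\|G_2\|\lesssim\eta\big(\|z\|+\|p/r\|\big)+\Gamma .
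\]
Lemma~\ref{weighted} inside the cone, and the energy bound for $r\ge T_1-T$, give $\int^T\|p/r\|^2dt<\infty$. Here and below the norms are over $(0,\infty)$.

Let $\mathcal N=\|\cT(\phi)\|^2+\int(p_r^2+k^2\cos2\phi\,p^2/r^2)\,r\,dr$. Then $\|\cT(\phi)\|^2+\|p\|_H^2\lesssim\mathcal N+C$, and
\[
\dot{\mathcal N}=2\int\Big(p_rF_r+\frac{k^2\cos2\phi}{r^2}pF-\frac{k^2\sin2\phi}{r^2}p^3\Big)r\,dr\lesssim\|p\|_H\big(\|p\|_H+\Gamma+\|p/r\|^2\big).
\]
By Gronwall's inequality, $\|\cT(\phi)\|+\|p\|_H$ is bounded.

Let $U=\phi-\phi_*$ and $U_1=\chi(2r/(T_1-T))\phi$. Then $\|U_1\|_H\lesssim\eta$. Ladyzhenskaya's inequality for $\nabla(U_1e^{ik\theta})$ gives
\[
\|U_1^3/r^2\|\le\|U_1\|_\infty\|U_1/r\|_{L^4}^2\lesssim\eta^2\|U\|_{\cH^2}+C .
\]
On the other hand, $\|U\|_{\cH^2}\lesssim\|\cT(\phi)\|+\|U_1^3/r^2\|+C$. In these two estimates only the additive constant depends on the solution and the cone. So $U$ is bounded in $\cH^2$, contrary to Lemma~\ref{local}.

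\paragraph{Step 5: conclusion.} If $N=1$, then $\iota=N'=\pm1$, and \eqref{bog} gives $\int_0^\tau(p^2+q^2)\,r\,dr\to0$. In general, $\mathrm e\,r\ge2k|\phi_r\sin\phi|$ and $\phi(\infty)=\pi$. Counting the energy inside and outside the cone, we obtain
\[
E(0)\ge4k\pi\big(N+|1-N'|\big).
\]
If $E(0)<12k\pi$, this forces $N=N'=1$, because $N'\equiv N\pmod 2$. \qed

\end{document}
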